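\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,esint,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator*{\Av}{Av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Random walk on square ice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Square ice is the uniform random orientation of $\Z^2$ with two incoming and two outgoing edges at every vertex. We prove that the random walk which follows the arrows has mean-square displacement of order $t\sqrt{\log t}$. We find its exact asymptotics in terms of the variance of the height function, and we prove an invariance principle on this scale. The proof applies to a general class of mixing, divergence-free planar environments. It needs neither Gaussianity nor a decomposition into independent scales.
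\end{abstract}

\maketitle

\section{Introduction, notation and results}

Orient the edges of $\Z^2$, and write $\omega(x,y)=-\omega(y,x)=1$ if the edge between the neighbours $x$ and $y$ points to $y$. The orientation obeys the \emph{ice rule} if
\begin{equation}\label{ice}
\sum_{y\sim x}\omega(x,y)=0,\qquad x\in\Z^2.
\end{equation}
It then has a \emph{height function} $h$ on the faces, unique up to an additive constant: $\omega(x,y)$ is the height on the left of the step from $x$ to $y$ minus the height on its right. We view $h$ as a function on $\R^2$, constant on each face $x+[0,1)^2$. \emph{Square ice} is the limiting law of $\omega$ for uniformly chosen height functions on large domains with constant boundary values (see Section \ref{s:ice}). Its height variance
\[
v(r):=\E\big[(h(r,0)-h(0,0))^2\big]
\]
is of order $\log r$ \cite{DHLRR,DKMO}.

Given $\omega$, the walk $X$ starts at the origin and jumps from $x$ to a neighbour $y$ at rate $\frac12(1+\omega(x,y))$. On square ice it thus takes each of the two outgoing edges at rate one. We want to find the growth of
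\[
E(t):=\E[|X_t|^2],
\]
where the average is over both the walk and the environment.

Walks in divergence-free environments are diffusive under the $H_{-1}$ condition \cite{KT}, which here asks that $v$ be bounded. Square ice misses this condition by a logarithm; see \cite{KT,T} for background on such borderline environments. For a diffusion whose stream function is a smoothed Gaussian free field, T\'oth and Valk\'o \cite{TV} predicted $E(t)\asymp t\sqrt{\log t}$. They proved time-averaged bounds $t\log\log t$ and $t\log t$ by the resolvent method of \cite{KO,LQSY}. Ledger, T\'oth and Valk\'o \cite{LTV} brought that method to the randomly oriented Manhattan lattice, and \cite{N} is more recent work on their three-dimensional model.

In the Gaussian case the prediction was confirmed up to powers of $\log\log t$ in \cite{CHT}, and without such corrections in \cite{CMOW}. Armstrong, Bou-Rabee and Kuusi \cite{ABK} proved an almost sure invariance principle, with the exact constant, when the stream matrix is a sum of independent finite-range fields, one for each scale. These results rest on the independence of Fourier modes, lines or scales. The constraint \eqref{ice} offers no such structure, and to our knowledge no rate of superdiffusivity was known for square ice.

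Our main theorem gives the exact rate. Put
\[
D(t):=\sqrt{2v(\sqrt t\,)}.
\]

\begin{thm}\label{main}
For the walk on square ice, as $t\to\infty$,
\[
E(t)\sim 2tD(t)\asymp t\sqrt{\log t}.
\]
Moreover, the conditional law given $\omega$ of $\big(X_{st}/\sqrt{tD(t)}\big)_{s\ge0}$ converges weakly on Skorokhod space, in probability, to the law of standard planar Brownian motion.
\end{thm}

The Coulomb gas value $v(r)\sim6\pi^{-2}\log r$, which we neither prove nor use, corresponds to $E(t)\sim\frac{2\sqrt6}{\pi}t\sqrt{\log t}$.

Only four properties of square ice enter the proof. Let $B(x,r)$ be the disc of radius $r$ about $x$, let $B_r=B(0,r)$, and let $\|\cdot\|_k$ be the norm of $L^k(\PP)$.
\begin{enumerate}
\item[(A1)] The law of $h$, modulo constants, is invariant under translations by $\Z^2$, under rotation by $\pi/2$, and under $h\mapsto-h$.
\item[(A2)] There is $\gamma>0$ such that for $1\le r<R$, if an event $U$ depends on the edges in $B_r$ and an event $U'$ on the edges outside $B_R$, then
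\[
|\PP(U\cap U')-\PP(U)\PP(U')|\le C(r/R)^\gamma.
\]
\item[(A3)] If $r\ge1$ and $f$ is supported in $B_r$, with $|f|\le r^{-2}$ and $\int f=0$, then $\|\int fh\|_k\le Ck^2$ for all $k\ge1$.
\item[(A4)] $v(r)\ge c\log r$ for some $c>0$ and all large $r$.
\end{enumerate}

\begin{thm}\label{general}
The conclusions of Theorem \ref{main} hold for every random antisymmetric $\omega$ with values in $[-1,1]$ that satisfies \eqref{ice} and \textup{(A1)--(A4)}.
\end{thm}

\subsection*{Notation and outline of the proof}

Cut every face along a diagonal, and extend functions on $\Z^2$ to be affine on each triangle. Let $\psi=2h$, let $J$ be the counterclockwise rotation by $\pi/2$, and let $G$ be the generator of the walk. For finitely supported $\varphi$,
\begin{equation}\label{form}
-\sum_x\varphi(x)Gf(x)=\frac12\int\nabla\varphi\cdot(I+\psi J)\nabla f.
\end{equation}
This follows from \eqref{ice} and two identities in which $xy$ runs counterclockwise over the sides of a face $F$:
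\begin{equation}\label{face}
\begin{aligned}
\int_F\nabla\varphi\cdot\nabla f&=\frac12\sum_{xy}(\varphi(y)-\varphi(x))(f(y)-f(x)),\\
\int_F\nabla\varphi\cdot J\nabla f&=\frac12\sum_{xy}\big(\varphi(y)f(x)-\varphi(x)f(y)\big).
\end{aligned}
\end{equation}

Fix a smooth radial probability density $\rho$ supported in the annulus $\{\frac12\le|x|\le1\}$, and set
\[
\rho_n=4^{-n}\rho(2^{-n}\,\cdot\,),\qquad \psi_n=\rho_n*\psi,\qquad V_n=\E\big[(\psi_0(0)-\psi_n(0))^2\big].
\]
For $n\ge1$, an \emph{$n$-box} is a square $Q=x_Q+[-2^{n-1},2^{n-1}]^2$ with $x_Q\in\Z^2$. Put $c_Q=\psi_n(x_Q)$. Let $\cG(Q)\subset L^2(Q;\R^2)$ consist of the gradients of lattice functions on $Q$, and $\cG_0(Q)$ of the gradients of those that vanish on $\partial Q$. For $c\in\R$ and $p,q\in\R^2$ define
\begin{equation}\label{var}
\begin{aligned}
\cE_Q^c(e,j)&=\fint_Q|e|^2+|j-(\psi-c)Je|^2,\\
A_Q^c(p,q)&=\min\big\{\cE^c_Q(e,j):\ e\in p+\cG_0(Q),\ j\in q+\cG(Q)^\perp\big\}.
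\end{aligned}
\end{equation}
We omit $c$ when $c=c_Q$. The minimiser is unique, is linear in $(p,q)$, and has mean $(p,q)$ over $Q$. Minimising over $j$ first gives
\begin{equation}\label{minmax}
A_Q(p,q)=\min_{e\in p+\cG_0(Q)}\ \max_{z\in\cG(Q)}\fint_Q|e|^2-|z|^2+2z\cdot\big(q-(\psi-c_Q)Je\big).
\end{equation}
By \eqref{face} this does not depend on the choice of diagonals. Hence (A1) gives, for every $n$-box,
\[
\E A_Q(p,q)=\alpha_n|p|^2+\beta_n|q|^2.
\]
One should think of $\alpha_n$ and $1/\beta_n$ as an upper and a lower estimate of the diffusivity on scale $2^n$.

For $p=0$, \eqref{minmax} is a finite-volume version of the variational formula used in \cite{LTV}. The key step there is to insert a test function that is linear in the environment. We do the same, but repeatedly: each test function covers about $n^{3/4}$ dyadic scales and is combined with the exact minimisers on scale $2^n$. The resulting recursion involves only $\alpha_n$ and $\beta_n$, which is why mixing can replace independence. It is derived in Section \ref{s:rec}. Section \ref{s:match} shows that the upper and lower estimates match, Section \ref{s:walk} transfers this to the walk, and Section \ref{s:ice} checks (A1)--(A4) for square ice.

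Several tools are borrowed. Variational principles like \eqref{var} were used for convection--diffusion problems in \cite{FP}, and $A_Q$ is a lattice version of the coarse-grained matrices of \cite{AK,ABK}. Homogenisation scale by scale is the strategy of \cite{CMOW,ABK}. The idea in Section \ref{s:match}, that almost additive energies force the two estimates together, comes from \cite{AS,AK}. Section \ref{s:walk} uses the martingale approximation described in \cite{KLO}.

Constants $c,C$ may change from line to line. We write $g=\lceil(\log n)^2\rceil$. A quantity is \emph{negligible} if it is $O(n^{-L})$ for every $L$; an example is $2^{-cg}$. A random variable is \emph{tame} if each of its moments grows at most polynomially in $n$. An event of negligible probability contributes a negligible amount to the mean of a tame variable.

\section{Proof of the recursive bounds}\label{s:rec}

We assume (A1)--(A4) until the end of Section \ref{s:walk}. For an $n$-box $Q$, let $\Lambda_Q$ be one plus the oscillation of $\psi$ on $B(x_Q,2^{n+2})$.

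\begin{lem}[Deterministic estimates]\label{det}\
\begin{enumerate}[(i)]
\item $A^c_Q(p,q)=A_Q(p,q-(c_Q-c)Jp)$.
\item Tile $Q$ by equal boxes $Q'$, and choose vectors $p',q'$ for each of them. If $(e_0,j_0)$ is admissible for $A_Q(p,q)$, then
\[
A_Q(p,q)^{1/2}\le\Big(\Av_{Q'}A^{c_Q}_{Q'}(p',q')\Big)^{1/2}+C\Lambda_Q\Big(\fint_Q|e_0-p'|^2+|j_0-q'|^2\Big)^{1/2},
\]
where $\Av$ denotes the average. In particular $A_Q\le\Av_{Q'}A_{Q'}^{c_Q}$.
\item If $e\in\cG(Q)$ and $j\in\cG_0(Q)^\perp$, then
\[
\Big(q\cdot\fint_Qe+p\cdot\fint_Qj\Big)^2\le A_Q^c(p,q)\,\cE_Q^c(e,j).
\]
\item Let $(e,j)$ be the minimiser for $A_Q(p,q)$, and let $z=j-(\psi-c_Q)Je$. Then $\fint_Qe\cdot z=p\cdot q$ and $\fint_Q|e-z|^2=A_Q(p,q)-2p\cdot q$. Consequently $\alpha_n\beta_n\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) holds because $J\cG_0(Q)\subset\cG(Q)^\perp$.

For (ii), add to $(e_0,j_0)$, on each $Q'$, the minimiser for $A^{c_Q}_{Q'}(p',q')$ minus $(p',q')$. Extension by zero maps $\cG_0(Q')$ into $\cG_0(Q)$ and $\cG(Q')^\perp$ into $\cG(Q)^\perp$, so the new pair is admissible. Now use the triangle inequality.

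For (iii), let $(e',j')$ be the minimiser for $A_Q^c(p,q)$. By orthogonality and the antisymmetry of $J$, the bracket equals
\[
\fint_Qe\cdot j'+e'\cdot j=\fint_Qe\cdot\big(j'-(\psi-c)Je'\big)+e'\cdot\big(j-(\psi-c)Je\big),
\]
and Cauchy--Schwarz applies.

In (iv), $e\cdot z=e\cdot j$, which has mean $p\cdot q$. The second identity follows. It gives $\alpha_n|p|^2+\beta_n|q|^2\ge2p\cdot q$ for all $p,q$, so $\alpha_n\beta_n\ge1$.
\end{proof}

We use (A2) through Davydov's covariance inequality. If $Y$ depends on the edges in $B(x,r)$ and $Y'$ on those outside $B(x,R)$, then
\begin{equation}\label{cov}
|\Cov(Y,Y')|\le C(r/R)^{\gamma/2}\|Y\|_4\|Y'\|_4.
\end{equation}

\begin{lem}[Moment estimates]\label{mom}\
\begin{enumerate}[(i)]
\item For an $n$-box, $\|\Lambda_Q\|_k\le Cn(n+k)^2$. The coefficients of $A_Q$ are at most $C\Lambda_Q^2$, and so are tame.
\item If $0\le l-i\le2g$ and $|x-y|\le2^l$, then for large $n$
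\[
\PP\big(|\psi_i(x)-\psi_l(y)|>n^{1/100}\big)\le\exp(-n^{c}).
\]
\item Let $K$ be a bounded function with $\int K=0$, supported in $\{\frac12\le|x|\le2\}$, and let $Y_i=4^{-i}K(2^{-i}\,\cdot\,)*\psi$. Then $\|\sum_{n\le i<m}Y_i(0)\|_4\le C\sqrt{m-n}$.
\item For $n\le m$ we have $\E[(\psi_n(0)-\psi_m(0))^2]=V_m-V_n+O(1)$. Also $V_n\asymp n$ for large $n$, and $D(t)=\sqrt{V_n}+O(1)$ if $2^n\le\sqrt t<2^{n+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Telescoping over scales and using (A3) gives
\[
\|\psi_i(x)-\psi_l(y)\|_k\le Ck^2(l-i+1)\qquad\text{for } i\le l,\ |x-y|\le2^{l+3}.
\]
Also $\|\psi(x)-\psi_0(x)\|_k\le C$. Taking a maximum over $O(4^n)$ faces costs a bounded factor in $L^k$ when $k\ge n$. This bounds $\Lambda_Q$, and constant test fields bound $A_Q$. Markov's inequality with $k=n^{1/1000}$ gives (ii).

The variable $Y_i(0)$ is centred, by (A1). Since $\int K=0$ and annuli are connected, it depends only on the edges within distance $2$ of $\{2^{i-1}\le|x|\le2^{i+1}\}$. So \eqref{cov} gives $|\E Y_i(0)Y_l(0)|\le Ce^{-c|i-l|}$. For $i_1\le\dots\le i_4$ it gives
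\[
|\E Y_{i_1}(0)\cdots Y_{i_4}(0)|\le C\exp\big(-c\max(i_2-i_1,\,i_4-i_3)\big).
\]
Summing proves (iii).

Now take $K=\rho_0-\rho_1$, so that $Y_i=\psi_i-\psi_{i+1}$. The covariance bound gives the first claim of (iv), and $V_n\le Cn$. For $x=(\lfloor\sqrt t\rfloor,0)$, the difference $\psi(x)-\psi(0)$ equals $\sum_{i<n-3}(Y_i(x)-Y_i(0))$ up to an error bounded in $L^2$. In this range of indices, $|\E Y_i(x)Y_l(0)|\le Ce^{-c(n-\min(i,l))}$, and these bounds sum to $O(1)$. Hence $2v(\sqrt t\,)^{1/2}=(2V_n)^{1/2}+O(1)$. Together with (A4) this proves the rest.
\end{proof}

\subsection*{Linear test functions}

\begin{prop}\label{rec}
For every $L\ge1$ there are $C$ and $n_0$ with the following property. Suppose that $n\ge n_0$, and that $d,\theta>0$ satisfy
\[
n/L\le d^2\le Ln,\qquad\alpha_n\le\theta d,\qquad\beta_n\le\theta/d.
\]
Put $d_m=(d^2+V_m-V_n)^{1/2}$. Then for all $m\ge2n$,
\begin{equation}\label{recb}
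\alpha_m\le(1+Cn^{-1/10})\,\theta d_m,\qquad\beta_m\le(1+Cn^{-1/10})\,\theta/d_m.
\end{equation}
\end{prop}

\begin{proof}
Note that $\theta\ge1$ by Lemma \ref{det}(iv). By Lemma \ref{mom}(iv), $V_m-V_n\ge\max(-C,cm-Cn)$, so $d_m^2\asymp m$ for all $m\ge n$, with constants depending only on $L$. It therefore suffices to prove \eqref{recb} with the factor $1+Cn^{-2/5}$ when
\[
n^{3/4}\le m-n\le3n^{3/4}.
\]
Indeed, any $m\ge2n$ is reached by a sequence $n=n_1<n_2<\cdots$ of such steps, and $\sum_in_i^{-2/5}\le Cn^{-3/20}$.

Let $K$ be the radial solution of $\Delta K=\rho_0-\rho_1$ that vanishes for $|x|\ge2$. It exists, and is constant for $|x|\le\frac12$, by Newton's theorem. Define
\[
Z=\sum_{i=n+g}^{m-g-1}\nabla\big(K(2^{-i}\,\cdot\,)\big)*\psi,\qquad M=\nabla Z,\qquad\zeta=\tr M=\psi_{n+g}-\psi_{m-g}.
\]
The matrix $M(x)$ is symmetric and depends only on the edges outside $B(x,2^{n+g-2})$. On an $m$-box $Q$,
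\begin{equation}\label{crude}
|Z|\le C2^{m-g}\Lambda_Q,\qquad|M|\le Cn\Lambda_Q,\qquad|\nabla M|\le C2^{-n-g}\Lambda_Q.
\end{equation}
At lattice points, Lemma \ref{mom} gives
\begin{equation}\label{W}
\E|M|^4\le Cn^{3/2},\qquad W:=\E\zeta^2=V_m-V_n+O(g)=O(n^{3/4}).
\end{equation}
Rotation invariance gives $\E[\zeta M]=\frac12WI$. Since $Z$ is stationary, two integrations by parts show that $\E[M^2]$ and $\E[\zeta M]$ have the same integral over a face. So by \eqref{crude}, $\E[M^2]=\frac12WI$ up to a negligible error.

Take a smooth $\eta$ with values in $[0,1]$ and compact support in the interior of $Q$. Let it equal $1$ at distance at least $2^{m-g}$ from $\partial Q$, with $|\nabla\eta|\le C2^{g-m}$. Tile $Q$ by $n$-boxes $Q'$, with centres $x'$. We apply Lemma \ref{det}(ii) in two ways.
\begin{enumerate}[(a)]
\item For $|p|=1$ and $q=0$, take $e_0=p$, $j_0=J\nabla(\eta Z\cdot p)$ and $(p',q')=(p,JM(x')p)$.
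\item For $p=0$ and $|q|=1$, put $w=-d^{-2}Jq$. Take for $e_0$ the gradient of the piecewise affine interpolation of $\eta Z\cdot w$, and take $j_0=q$ and $(p',q')=(M(x')w,q)$.
\end{enumerate}
By \eqref{crude}, $|e_0-p'|+|j_0-q'|$ is at most $Cn\Lambda_Q$ in a boundary layer of relative area $C2^{-g}$, and at most $C2^{-g}\Lambda_Q$ elsewhere. So the last term in Lemma \ref{det}(ii) is negligible in $L^2(\PP)$.

Write $c_{Q'}-c_Q=\zeta(x')+\delta$. By Lemma \ref{mom}(ii), $|\delta|\le2n^{1/100}$ outside an event of negligible probability. By Lemma \ref{det}(i),
\[
A^{c_Q}_{Q'}(p',q')^{1/2}\le A_{Q'}\big(p',q'-\zeta(x')Jp'\big)^{1/2}+|\delta|\,A_{Q'}(0,Jp')^{1/2}.
\]
The form $A_{Q'}$ depends on the edges in $B(x',2^{n+1})$, while its arguments here are functions of $M(x')$. All of them are tame. Hence by \eqref{cov}, up to a negligible error,
\begin{equation}\label{step}
\big(\E A_Q(p,q)\big)^{1/2}\le\big(\alpha_n\E|p'|^2+\beta_n\E|q'-\zeta Jp'|^2\big)^{1/2}+2n^{1/100}\big(\beta_n\E|p'|^2\big)^{1/2}.
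\end{equation}

In case (a), the identity $JM+MJ=\zeta J$ gives $q'-\zeta Jp'=-MJp$. So \eqref{step} yields
\[
\alpha_m\le\theta d\Big(1+\frac W{2d^2}+Cn^{-2/5}\Big).
\]
In case (b), $\E|p'|^2=W/(2d^4)$ up to a negligible error, and by \eqref{W}
\[
\E|q-\zeta JMw|^2=1-\frac W{d^2}+O(n^{-1/2}).
\]
So \eqref{step} yields
\[
\beta_m\le\frac\theta d\Big(1-\frac W{2d^2}+Cn^{-2/5}\Big).
\]
Finally, \eqref{W} gives $(d_m/d)^{\pm1}=1\pm W/(2d^2)+O(n^{-1/2})$.
\end{proof}

Apply the proposition with $L=1$, $n=n_0$ and a large $\theta$. Since $\alpha_m\beta_m\ge1$, we obtain
\begin{equation}\label{order}
\alpha_m\asymp m^{1/2},\qquad\beta_m\asymp m^{-1/2}.
\end{equation}

\section{Proof that the upper and lower bounds match}\label{s:match}

\begin{prop}\label{sharp}
As $m\to\infty$, $\alpha_m\sim\sqrt{V_m}$ and $\beta_m\sim1/\sqrt{V_m}$.
\end{prop}

By \eqref{order} we may apply Proposition \ref{rec} with $d^2=\alpha_n/\beta_n$, $\theta^2=\alpha_n\beta_n$ and a fixed $L$. For fixed $n$ we have $d_m\sim\sqrt{V_m}$. Since $\alpha_m\beta_m\ge1$, it is therefore enough to show that
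\begin{equation}\label{goal}
\liminf_{n\to\infty}\alpha_n\beta_n=1.
\end{equation}

Let $Q$ be the $n$-box centred at the origin. Its dyadic sub-boxes of side $2^{n-k}$ form \emph{generation $k$}. For a sub-box $Q'$ put
\[
\widehat A_{Q'}(p,q)=A^{c_Q}_{Q'}(n^{-1/4}p,n^{1/4}q),\qquad\bar A_n=\E\widehat A_Q.
\]
We identify quadratic forms with symmetric matrices. By \eqref{order}, the sequence $\bar A_n$ is bounded.

\begin{lem}\label{conc}
There are $\varepsilon_n\to0$ such that for each $Q'$ of generation at most $g$, the inequality $\widehat A_{Q'}\le\bar A_{n-2g}+\varepsilon_nI$ fails with negligible probability, uniformly in $Q'$.
\end{lem}

\begin{proof}
By subadditivity, $\widehat A_{Q'}\le\Av\widehat A_{Q''}$, where $Q''\subset Q'$ runs over at least $4^g$ boxes of generation $2g$. Let $\widetilde A_{Q''}(p,q)=A_{Q''}(n^{-1/4}p,n^{1/4}q)$. Its mean is $\bar A_{n-2g}+o(1)$. Outside an event of negligible probability, $|c_{Q''}-c_Q|\le n^{1/100}$ for all $Q''$, by Lemma \ref{mom}(ii). Lemma \ref{det}(i) then gives
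\[
|\widehat A_{Q''}-\widetilde A_{Q''}|\le Cn^{-2/5}\tr\widetilde A_{Q''}.
\]
It remains to note that $\Av\widetilde A_{Q''}$ has negligible variance. Indeed, all but a fraction $C2^{-g}$ of the pairs of boxes are $2^{g/2}$ side lengths apart, and \eqref{cov} applies to those pairs.
\end{proof}

We also need a version of the div--curl lemma of Murat and Tartar in which only local averages are bounded.

\begin{lem}\label{divcurl}
Along a sequence $n\to\infty$, let $e_n\in\cG(Q)$ and $j_n\in\cG_0(Q)^\perp$, and regard them as fields on the unit square by rescaling $Q$. Let $\Pi$ be the operator that averages over the boxes of generation $\lceil30\log_2n\rceil$. Suppose that $e_n$ and $j_n$ have $L^2$ norm $O(n^5)$, and that $\Pi e_n$ and $\Pi j_n$ converge weakly in $L^2$ to constant vectors $\bar e$ and $\bar\jmath$. Then $e_n\cdot j_n\to\bar e\cdot\bar\jmath$ as distributions on the open square.
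\end{lem}

\begin{proof}
Let $\delta\le n^{-30}$ be the side of the averaging boxes. Let $\varphi$ be a smooth test function, supported in a smaller concentric square $U$. Write $e_n=\nabla u_n$ with $\int_Uu_n=0$. The function $\varphi u_n$ is within $C2^{-n}n^5$ in $H^1$ of its piecewise affine interpolation, whose gradient is orthogonal to $j_n$. Hence
\[
\int\varphi\,e_n\cdot j_n=-\int u_n\nabla\varphi\cdot j_n+o(1).
\]
Let $u_n'$ be a mollification of $u_n$ on scale $\sqrt\delta$. Both $u_n-u_n'$ and the mollification of $e_n-\Pi e_n$ have norm $O(\sqrt\delta\,n^5)$ in $L^2(U)$. So $u_n'$ is bounded in $H^1(U)$, and it converges in $L^2(U)$ to an affine function $u$ with gradient $\bar e$. In the last integral, replacing $u_n$ by $u'_n$ costs $O(\sqrt\delta\,n^{10})$. Then replacing $j_n$ by $\Pi j_n$ costs $O(\delta n^5)$, by the Poincar\'e inequality. The limit is therefore $-\int u\nabla\varphi\cdot\bar\jmath=\bar e\cdot\bar\jmath\int\varphi$.
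\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Choose a subsequence along which $\tr\bar A_n$ tends to its upper limit and $\bar A_n$ converges, say to $\bar A(p,q)=\alpha|p|^2+\beta|q|^2$. We show that $\alpha\beta=1$, which gives \eqref{goal}.

Taking expectations in Lemma \ref{conc} gives $\bar A_n\le\bar A_{n-2g}+o(1)$. By the choice of the subsequence, $\bar A_{n-2g}\to\bar A$. Thus $\widehat A_Q$ is tame, is at most $\bar A+o(1)$ outside an event of negligible probability, and has mean tending to $\bar A$. It follows that $\widehat A_Q\to\bar A$ in probability. In any fixed generation, each $\widehat A_{Q'}$ is at most $\bar A+o(1)$ with high probability, and their average is at least $\widehat A_Q$. So these forms also tend to $\bar A$ in probability.

After passing to a further subsequence, we can therefore fix an environment such that
\begin{itemize}
\item $\widehat A_{Q'}\to\bar A$ for the boxes of each fixed generation;
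\item $\widehat A_{Q'}\le CI$ for all boxes of generation $\lceil30\log_2n\rceil$;
\item $\Lambda_Q\le n^4$.
\end{itemize}
The second point uses Lemma \ref{conc} and a union bound over polynomially many boxes. Normalise $\psi$ so that $c_Q=0$, and compute all energies with $c=0$. Define the pointwise linear map
\[
(e,j)\mapsto(e^*,j^*),\qquad e^*=j-\psi Je,\quad j^*=e+\psi Je^*.
\]
It preserves the energy density, and
\begin{equation}\label{prod}
e\cdot j=e\cdot e^*=e^*\cdot j^*.
\end{equation}
Suppose that $(e,j)$ is the minimiser for $A^0_{Q'}(p,q)$. Its Euler--Lagrange equations say that $e^*\in\cG(Q')$ and $j^*\in\cG_0(Q')^\perp$. Pairing it with constant fields gives
\begin{equation}\label{deriv}
\fint_{Q'}j^*=\tfrac12\nabla_pA^0_{Q'}(p,q),\qquad\fint_{Q'}e^*=\tfrac12\nabla_qA^0_{Q'}(p,q).
\end{equation}

Call $(n^{1/4}e,n^{-1/4}j)$ the \emph{normalisation} of a pair $(e,j)$. If $e\in\cG(Q')$ and $j\in\cG_0(Q')^\perp$, then Lemma \ref{det}(iii) gives
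\begin{equation}\label{avg}
\Big|\fint_{Q'}(n^{1/4}e,n^{-1/4}j)\Big|^2\le|\widehat A_{Q'}|\,\cE^0_{Q'}(e,j).
\end{equation}

Fix a unit vector $w$, and let $(e,j)$ be the minimiser on $Q$ for $(n^{-1/4}w,n^{1/4}w)$. Its energy is bounded. So the normalisations of $(e,j)$ and $(e^*,j^*)$ have norm $O(n^5)$ in $L^2$ of the unit square. By \eqref{avg}, their images under $\Pi$ are bounded in $L^2$.

To find the weak limits, fix a generation, and glue the minimisers on its boxes, for the same data, into a pair $(e',j')$. This pair is admissible on $Q$, so
\[
\cE_Q^0(e'-e,j'-j)=\Av_{Q'}\widehat A_{Q'}(w,w)-\widehat A_Q(w,w)\to0.
\]
Apply \eqref{avg} on each $Q'$ to this difference and to its starred version, and use \eqref{deriv} for $(e',j')$. We find that the averages over $Q'$ of the normalisations of $(e,j)$ and $(e^*,j^*)$ tend to $(w,w)$ and $(\beta w,\alpha w)$ respectively. The generation was arbitrary, so Lemma \ref{divcurl} applies to both pairs. It gives $e\cdot j\to1$ and $e^*\cdot j^*\to\alpha\beta$. By \eqref{prod}, $\alpha\beta=1$.
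\end{proof}

\section{Proof of Theorem \ref{general}}\label{s:walk}

Let $t$ be large, and put
\[
m=\lfloor\log_2\sqrt t\rfloor,\qquad n=m-\lceil(\log m)^2\rceil,\qquad D=\sqrt{V_n}.
\]
Then $4^n/t$ is negligible, and $D\sim D(t)\asymp\sqrt{\log t}$ by Lemma \ref{mom}. Tile the plane by $n$-boxes. Shift the tiling by an independent uniform element of $\{1,\dots,2^n\}^2$, and regard it as part of the environment, which remains stationary. By \eqref{ice}, the rates into and out of any site both sum to $2$. So the environment seen from the walker is a stationary process, and the time-reversed walk has rates $\frac12(1-\omega(x,y))$.

\begin{lem}\label{fb}
Let $\kappa(x,y)=-\kappa(y,x)$ be a stationary function of the environment, defined for $x\sim y$, and let $\dv\kappa(x)=\sum_{y\sim x}\kappa(x,y)$. Then
\[
\E\sup_{s\le T}\Big(\int_0^s\dv\kappa(X_u)\,du\Big)^2\le CT\sum_{y\sim0}\E\,\kappa(0,y)^2.
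\]
\end{lem}

\begin{proof}
Let $N$ be the sum of $\kappa$ along the jumps of $X$, minus its compensator. Define $N'$ in the same way for the walk reversed from time $T$. In $N_s+N'_T-N'_{(T-s)-}$ the jumps cancel, and what remains is $-\int_0^s\dv\kappa(X_u)\,du$. Apply Doob's inequality to $N$ and $N'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Fix a unit vector $p$ and a constant $S\ge1$. On each box $Q$ of the tiling let $(e,j)$ be the minimiser for $A_Q(p,Dp)$, and let $z=j-(\psi-c_Q)Je$. Proposition \ref{sharp} gives $\E A_Q(p,Dp)=2D+o(D)$. Put $a_Q=\fint_Q|e|^2$. By Lemma \ref{det}(iv) and Cauchy--Schwarz,
\begin{equation}\label{small}
\E\fint_Q|e-z|^2=o(D),\qquad\E|a_Q-D|=\E\Big|\fint_Qe\cdot(e-z)\Big|=o(D).
\end{equation}
Write $e=\nabla f$ with $f(x)=p\cdot x+\chi(x)$, where $\chi$ vanishes on the boundaries of the boxes. Then
\begin{equation}\label{dec}
p\cdot X_s=N_s+\chi(0)-\chi(X_s)+\int_0^sGf(X_u)\,du,
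\end{equation}
where $N$ is a martingale given the environment. We first show that the other terms are $o(\sqrt{tD})$ in $L^2$, even after taking the supremum over $s\le St$.

\emph{The corrector.} The effective resistance between any two sites of an $n$-box is at most $Cn$. Hence $\sup_Q\chi^2\le Cn\int_Q|\nabla\chi|^2\le Cn4^n(D+\Lambda_Q)^2$, and Lemma \ref{mom}(i) gives $\|\chi(0)\|_n\le Cn^42^n$. Summing over the jumps and using stationarity,
\begin{equation}\label{chi}
\Big\|\sup_{s\le St}|\chi(X_s)|\Big\|_n\le(1+2St)^{1/n}\|\chi(0)\|_n=o(\sqrt t\,).
\end{equation}

\emph{The drift.} On $Q$ we have $(I+\psi J)e=(e-z)+j+c_QJe$. Both $j-Dp$ and $J(e-p)$ are orthogonal to $\cG(Q)$. So for finitely supported $\varphi$, \eqref{form} gives
\[
-2\sum_x\varphi(x)Gf(x)=\int\nabla\varphi\cdot F-\int\varphi\,\nabla\psi_m\cdot Jp,
\]
where $F=e-z+(c_Q-\psi_m)Jp$ on $Q$. By \eqref{small} and (A3),
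\[
\E\fint_Q|F|^2=o(D)+O((m-n)^2)=o(D),\qquad\|\nabla\psi_m(x)\|_2\le C2^{-m}.
\]
On each triangle, the components of $\nabla\varphi$ are differences of $\varphi$ along lattice edges. Therefore $Gf=\dv\kappa+R$, where $\kappa$ and $R$ are stationary, $\E\kappa^2=o(D)$ and $\E R^2\le C/t$. By Lemma \ref{fb}, the supremum of the integral in \eqref{dec} has second moment $o(tD)+O(t)$.

\emph{The martingale.} We have $\langle N\rangle_s=\int_0^sb(X_u)\,du$, where
\[
b(x)=\sum_{y\sim x}\tfrac12(1+\omega(x,y))(f(y)-f(x))^2.
\]
Write $b=\sum_Qb_Q$, where $b_Q$ collects the edges of $Q$, those on $\partial Q$ with weight $\frac12$. By \eqref{face}, $\sum_xb_Q(x)=4^na_Q$. Let $1_Q$ be the indicator of the $4^n$ sites of the half-open box, and let $a=\sum_Qa_Q1_Q$.

The function $b_Q-a_Q1_Q$ has sum zero and $\ell^1$ norm at most $2\cdot4^na_Q$. By the resistance bound, it is the divergence of a flow in $Q$ with energy at most $Cn16^na_Q^2$. Thus $b-a=\dv\kappa'$ for a stationary $\kappa'$ with $\E\kappa'^2\le Cn4^n\E a_Q^2=o(t)$. Lemma \ref{fb} and \eqref{small} now show that
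\[
\frac{\langle N\rangle_{st}}{tD}\to s\quad\text{in }L^1,\qquad s\le S.
\]

In particular $\E(p\cdot X_t)^2\sim\E N_t^2\sim tD$. Summing over the two coordinate directions gives $E(t)\sim2tD(t)$.

The martingale $N$ is linear in $p$. By polarisation, the bracket matrix of the rescaled vector martingale tends to $sI$. By \eqref{chi}, its largest jump tends to zero in $L^2$. Every sequence $t\to\infty$ has a subsequence along which these two limits, and the error bounds for \eqref{dec}, hold conditionally on almost every environment, for all integers $S$. Along it, the martingale central limit theorem \cite[Thm.~7.1.4]{EK} gives convergence to standard Brownian motion. The law of $X$ given $\omega$ does not involve the tiling, so this proves the stated convergence in probability.
\end{proof}

\section{Bounds for square ice and proof of Theorem \ref{main}}\label{s:ice}

Divide the faces into even and odd ones, as on a chessboard. A \emph{circuit} is a simple cycle of faces in which consecutive faces are diagonal neighbours. We draw it through the centres of its faces, which all have the same parity. It is \emph{flat} if $h$ is constant on it.

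Let $\mu_\Gamma$ be the uniform measure on integer functions on the faces on or inside a circuit $\Gamma$ that vanish on $\Gamma$ and change by $\pm1$ across each edge. These measures have a Markov property: given that a circuit $\Gamma'$ is flat, and given the heights on and outside it, $h-h(\Gamma')$ has law $\mu_{\Gamma'}$ inside. The same holds when $\Gamma'$ is the outermost flat circuit of a given parity, or of a given height modulo $4$, that surrounds a given point in a given region.

The one substantial result that we import is the Russo--Seymour--Welsh estimate for square ice, in the following weak form.

\begin{thm}[\cite{DHLRR,DKMO}]\label{rsw}
There is $c>0$ such that for all large $r$, and every even circuit $\Gamma\subset B(x,8r)$ surrounding $B(x,4r)$, the following holds with $\mu_\Gamma$-probability at least $c$: some closed path of edge-adjacent faces with $h\ge3$ surrounds $B(x,r)$.
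\end{thm}

We deduce (A1)--(A4) from it by means of the spin representation and its FKG property, which are due to \cite{GP,L}. Arguments of this kind are familiar from \cite{GL,DKLM}; we give them in the form needed here.

We will use a topological fact. The outer boundary of a finite edge-connected component of $\{h>l\}$ contains a circuit of height $l$ around that component. In particular, suppose that a face or a flat circuit lies inside a flat circuit $\Gamma$ and has height at least $h(\Gamma)+2i+2$. Then it is separated from $\Gamma$ by nested circuits of heights $h(\Gamma)+2,\dots,h(\Gamma)+2i$.

\subsection*{Monotonicity and mixing}

Let $\Gamma$ be even. Under $\mu_\Gamma$, give an even face the colour $\sigma=+$ if $h\equiv0\pmod4$, and $\sigma=-$ otherwise. An even circuit is flat exactly when it is monochromatic.

Consider the planar graph of even faces with diagonal adjacency, and let $E^\pm(\sigma)$ be its set of edges with both ends coloured $\pm$. Given $\sigma$, a choice of residues $\pm1\pmod4$ on the odd faces comes from a height function exactly when its domain walls lie in $E^+\cup E^-$. With residue $1$ outside $\Gamma$, choices of residues correspond bijectively to even subgraphs. Hence
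\[
\mu_\Gamma(\sigma)\propto2^{\nu(E^+(\sigma))+\nu(E^-(\sigma))},
\]
where $\nu$ is the dimension of the cycle space. The function $\nu$ is increasing and supermodular. Moreover
\[
E^+(\sigma\wedge\sigma')=E^+(\sigma)\cap E^+(\sigma'),\qquad E^+(\sigma\vee\sigma')\supset E^+(\sigma)\cup E^+(\sigma'),
\]
and likewise for $E^-$ with $\wedge$ and $\vee$ exchanged. So $\sigma$ satisfies the FKG lattice condition. It is positively associated, and its conditional laws are increasing in the conditioning. Also, each colour inside $\Gamma$ has conditional probability at least $c$ given all the others.

\begin{lem}\label{mix}
There is $\gamma>0$ such that the following holds for $1\le r<R$ and all even circuits $\Gamma,\Gamma'$ surrounding $B(x,R)$.
\begin{enumerate}[(i)]
\item With $\mu_\Gamma$-probability at least $1-C(r/R)^\gamma$, there are circuits of both colours in $B(x,R)$ that surround $B(x,r)$.
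\item The laws of the arrows in $B(x,r)$ under $\mu_\Gamma$ and $\mu_{\Gamma'}$ are within $C(r/R)^\gamma$ in total variation.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s\le R/8$ be large, and condition on $\sigma$ outside $B(x,8s)$. We bound from below the probability of a $+$ circuit in $B(x,8s)$ around $B(x,s)$. It only decreases if we further condition a fixed circuit, as in Theorem \ref{rsw}, to be $-$. By that theorem and the Markov property, there is then with probability at least $c$ a circuit around $B(x,s)$ whose height is larger by $2$. Its colour is $+$. The same argument works with the colours exchanged. Applying it in successive annuli, from the outside in, proves (i).

For (ii), by the triangle inequality we may assume that $\Gamma'$ surrounds $\Gamma$. Inside $\Gamma$, the measure $\mu_\Gamma$ is $\mu_{\Gamma'}$ conditioned on $\Gamma$ being $+$, up to a shift of the heights. So we can reveal the two colourings face by face while keeping that of $\mu_{\Gamma'}$ below that of $\mu_\Gamma$. Do this from the outside in, and stop at the outermost $+$ circuit in $B(x,R)$ around $x$ of the lower colouring. This circuit is $+$ in both colourings, so we can use the same arrows inside it. Now apply (i).
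\end{proof}

By (ii), the law of the arrows under $\mu_\Gamma$ converges as the even circuit $\Gamma$ recedes to infinity. The limit $\PP$ is the square ice measure, and it inherits the Markov property. By (i),
\begin{equation}\label{flat}
\PP\big(\text{a flat even circuit in $B(x,R)$ surrounds $B(x,r)$}\big)\ge1-C(r/R)^\gamma.
\end{equation}

\begin{proof}[Proof of \textup{(A1)} and \textup{(A2)}]
Each $\mu_\Gamma$ is invariant under $h\mapsto-h$. Lattice symmetries map circuits to circuits, possibly changing their parity. So for (A1) we need only check that odd circuits give the same limit. Under $\mu_\Gamma$ with $\Gamma$ even and large, there is with high probability a $-$ circuit around any given disc. The outer boundary of its $-$ cluster is an odd circuit. This circuit is flat, since each of its steps separates two even faces of different heights. Conditioning on the outermost flat odd circuit shows that the two limits agree.

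For (A2) we may assume that $R/r$ is large. Condition on the outermost flat even circuit in $B_{R/2}$ around the origin, and on the arrows outside it. By \eqref{flat}, it surrounds $B_{\sqrt{rR}}$ except with probability $C(r/R)^{\gamma/2}$. When it does, Lemma \ref{mix}(ii) shows that the conditional probability of $U$ is within $C(r/R)^{\gamma/2}$ of $\PP(U)$.
\end{proof}

\subsection*{Nested circuits and moments}

Let $\Gamma_0$ be the outermost flat even circuit around a face $x$ in some given disc. As long as it exists, let $\Gamma_{i+1}$ be the outermost circuit inside $\Gamma_i$ that surrounds $x$ and has the colour opposite to $\Gamma_i$. Let $r_i$ be the distance from $x$ to $\Gamma_i$.

\begin{lem}\label{halve}
Given $\Gamma_0,\dots,\Gamma_i$, with probability at least $c$ either $\Gamma_{i+1}$ does not exist or $r_{i+1}\le r_i/2$.
\end{lem}

\begin{proof}
Say that $\Gamma_i$ is $+$, and let $\ell$ be a shortest segment from $x$ to $\Gamma_i$. If $r_i$ is bounded, then with probability at least $c$ all even faces inside $\Gamma_i$ and within distance $2$ of $\ell$ are $+$. In that case $\Gamma_{i+1}$ does not exist.

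If $r_i$ is large, put $s=r_i/100$, and place boundedly many points $y$ along $\ell$ at spacing $s/2$. Consider the event that for each $y$ some $+$ circuit in $B(y,8s)$ surrounds $B(y,s)$. Under $\mu_\Gamma$ with $\Gamma$ very large, this event has probability at least $c$, by FKG and the proof of Lemma \ref{mix}(i). The same holds after conditioning $\Gamma_i$ to be $+$, which produces the law $\mu_{\Gamma_i}$ inside $\Gamma_i$. On this event, the outer boundary of the union of these circuits is a $+$ circuit that surrounds $\ell$ and lies within distance $8s$ of it. It joins $\Gamma_i$ to $B(x,r_i/2)$, so no $-$ circuit inside $\Gamma_i$ surrounds that disc.
\end{proof}

\begin{proof}[Proof of \textup{(A3)}]
For $s\ge\frac12$, let $H(x,s)$ be the height of the outermost flat even circuit in $B(x,s)$ around the face $x$. If there is none, put $H(x,s)=h(x)$. Take the least integer $l$ such that $B_{2^lr}$ contains a flat even circuit around $B_{10r}$, and let $H_*$ be the height of the outermost one. We claim that for faces $x$ meeting $B_r$ and $\frac12\le s\le2r$,
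\begin{equation}\label{H}
\|H(x,s)-H_*\|_k\le Ck\log(4r/s).
\end{equation}

Fix $s$ and an integer $u\ge1$. Let $\mathcal C$ be the family of flat even circuits in $B(x,2^us)$ that surround $B(x,2^{-u}s)$. If $2^{-u}s<1$, require only that they surround $x$, and add the face $x$ to $\mathcal C$. Construct $\Gamma_0,\Gamma_1,\dots$ in $B(x,2^us)$.

Suppose that some member of $\mathcal C$ differs in height from $\Gamma_0$ by at least $2i+2$. By the topological fact, it is surrounded by $i$ nested circuits of alternating colours inside $\Gamma_0$. So $\Gamma_i$ exists and $r_i\ge2^{-u-1}s$. Since $r_0\le2^us$, the event of Lemma \ref{halve} has then occurred at most $2u+1$ times in $i$ steps. For $i=Cu$ with $C$ large, this has probability at most $e^{-cu}$. Thus, except with that probability, all heights in $\mathcal C$ differ by $O(u)$.

By \eqref{flat}, except with probability $Ce^{-cu}$, the heights in $\mathcal C$ include $H(x,s)$ and $H(x,s')$ for a given $s'\in[s,2s]$. When $s\ge r$ they also include $H_*$. So the corresponding differences have uniformly exponential tails. Summing over dyadic scales proves \eqref{H}.

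Now let $k$ be even, and let $x_1,\dots,x_k$ be faces meeting $B_r$. Let $s$ be the larger of $\frac12$ and one third of their least pairwise distance. Reflect the heights inside the circuit defining $H(x_i,s)$ about the height of that circuit, doing nothing if there is no such circuit. This preserves $\PP$ and the set of flat even circuits. It changes the sign of $h(x_i)-H(x_i,s)$. It leaves unchanged $H_*$, all the $H(x_l,s)$, and $h(x_l)$ for $l\ne i$. Averaging over these $k$ reflections, and using H\"older's inequality and \eqref{H}, we get
\[
\Big|\E\prod_i(h(x_i)-H_*)\Big|=\Big|\E\prod_i(H(x_i,s)-H_*)\Big|\le\big(Ck\log(4r/s)\big)^k.
\]
The proportion of $k$-tuples with $s\le\varepsilon r$ is at most $Ck^2\varepsilon^2$. So the average of the right-hand side over all $k$-tuples is at most $(Ck^2)^k$. Since $\int fh=\int f\,(h-H_*)$, this gives $\|\int fh\|_k\le Ck^2$.
\end{proof}

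\begin{proof}[Proof of \textup{(A4)}]
Let $x$ be the face containing the origin, and construct $\Gamma_0,\Gamma_1,\dots$ in $B(x,r/2)$. By \eqref{flat}, $\Gamma_0$ surrounds $B(x,cr)$ with probability at least $\frac12$. Condition on such a $\Gamma_0$ and on the heights outside it. The sequence $h(\Gamma_0),h(\Gamma_1),\dots$, continued by $h(x)$ when the circuits run out, is a martingale by the Markov property and symmetry. Each step from one circuit to the next has size at least $2$. So the conditional variance of $h(x)$ is at least four times the expected number of such steps. Among disjoint annuli around $x$, each one that contains circuits of both colours forces a step. By Lemma \ref{mix}(i), the expected number of steps is therefore at least $c\log r$.
\end{proof}

Square ice thus satisfies (A1)--(A4), and Theorem \ref{main} follows from Theorem \ref{general}.

\end{document}
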